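\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1}\enspace\ignorespaces}
\newcommand{\eps}{\varepsilon}
\newcommand{\calX}{\mathcal X}
\newcommand{\calK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\Oracle}{\mathtt{Oracle}}
\newcommand{\capa}{\operatorname{cap}}

\title{\Large\bf Optimal Oracle Complexity for Mixed Block Constraints\\ and Faster Multicommodity Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider feasibility problems in which $k$ convex blocks are coupled by $m$ packing and covering constraints, and an oracle minimizes a separable convex function over one block. We give a randomized algorithm that finds an $\eps$-approximate solution with $O(k\eps^{-1}\log m)$ oracle calls, regardless of the width. This is optimal up to a constant factor when $m\ge\operatorname{poly}(k/\eps)$. A deterministic cyclic algorithm loses only a factor of $\log k$. The earlier bounds were $O(k\rho\eps^{-2}\log m)$ for linear oracles of width $\rho$~\cite{Kol} and, for packing constraints, $k\eps^{-1}m^{o(1)}$ for convex oracles~\cite{CGS}.

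For maximum and concurrent multicommodity flow, this gives a deterministic $(1-\eps)$-approximation from $O(k\eps^{-1}\log m\log k)$ ordinary min-cost-flow computations, answering a question of Chen, Graur and Sidford. With the recent solver of~\cite{Wice}, the expected running time is $\widetilde O(km\eps^{-1})$ on all directed graphs.

We also solve explicit mixed packing and covering LPs with $N$ nonzeros deterministically in $\widetilde O(N\eps^{-1})$ work and $\widetilde O(\eps^{-1})$ depth, independently of the width.
\end{abstract}

\section{Introduction}
Let $\calX_1,\ldots,\calX_k$ be compact convex sets, let $A_1,\ldots,A_k$ be matrices with $m$ rows, and let $b\in\{+1,-1\}^m$, where $k,m\ge2$. We study the problem
\begin{equation}\label{eq:problem}
 \mbox{find}\quad x\in\calX_1\times\ldots\times\calX_k
 \quad\mbox{such that}\quad \sum_{i=1}^kA_ix_i\le b .
\end{equation}
We assume that $b_e(A_ix_i)_e\ge0$ for all $x_i\in\calX_i$. Rows with $b_e=1$ are then \emph{packing} rows, and rows with $b_e=-1$ are \emph{covering} rows. A point of $\calX_1\times\ldots\times\calX_k$ that violates no row by more than $\eps$ is an \emph{$\eps$-approximate solution}.

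Kolmogorov~\cite{Kol} showed that multiplicative weights (MWU), with the blocks taken in cyclic order, find such a solution after $O(k\rho\eps^{-2}\log m)$ linear optimizations over single blocks. Here the width $\rho$ bounds the entries $|(A_ix_i)_e|$ of the answers.\footnote{In~\cite{Kol} the sign condition is also imposed only on the answers, and the blocks need not be compact.} For large $m$, no method that outputs a convex combination of the answers of a linear oracle can do better: take $k$ copies, on disjoint rows, of the hard instance of Klein and Young~\cite{KY}. We therefore allow separable \emph{convex} costs, as in~\cite{BI,CGS}. In both of our applications this makes a call more expensive by only a polylogarithmic factor.

We attach to a point of block $i$ a vector $v$ of \emph{shares}, and let
\[
 \calK_i=\bigl\{(x,v)\in\calX_i\times[0,1]^m:\ (A_ix)_e\le b_ev_e\quad\forall e\in[m]\bigr\}.
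\]
So $x$ uses at most a $v_e$ fraction of a packing row, and supplies at least a $v_e$ fraction of a covering row. The blocks are accessed through the following procedure $\Oracle(i,c)$.
\begin{center}
\setlength{\fboxsep}{8pt}
\fbox{\begin{minipage}{0.9\textwidth}
\textbf{Input.} An index $i\in[k]$ and convex functions $c_1,\ldots,c_m:\mathbb R\to\mathbb R$.

\medskip
\textbf{Output.} A pair $(x,v)\in\calK_i$ minimizing $\sum_ec_e(v_e)$, and slopes $\pi_e\in\partial c_e(v_e)$ that certify its optimality:
\begin{equation}\label{eq:oracle}
 \langle\pi,v-v'\rangle\le0\qquad\forall(x',v')\in\calK_i .
\end{equation}
\end{minipage}}
\end{center}
For differentiable costs we have $\pi_e=c_e'(v_e)$, so only the minimizer has to be returned. If some $\calK_i$ is empty, the oracle says so, and~\eqref{eq:problem} is infeasible.

We give two algorithms. Share-R picks blocks at random, and Share-D visits them cyclically.

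\begin{theorem}\label{thm:main}
Let $\eps\in(0,1/2]$ and $\delta\in(0,1)$. With probability at least $1-\delta$, Share-R finds an $\eps$-approximate solution or correctly declares~\eqref{eq:problem} infeasible, using $O(k\eps^{-1}\log\frac m\delta)$ oracle calls. Share-D does so deterministically, using $O(k\eps^{-1}\log m\log k)$ calls.

Both algorithms need only differentiable piecewise-quadratic costs. Share-D can instead be run with piecewise-linear costs that have $O(\log\frac1\eps)$ pieces and whose slopes and breakpoints have $O(\log\frac{mk}\eps)$ bits.
\end{theorem}

The randomized bound is the best possible.

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that the following holds for all $k\ge2$, $\eps\le1/100$ and $m\ge(k/\eps)^C$. Every randomized algorithm that, with probability at least $2/3$, finds an $\eps$-approximate solution or correctly declares~\eqref{eq:problem} infeasible needs $\Omega(k\eps^{-1}\log m)$ oracle calls in the worst case. This is true even if all rows are packing rows of width $1$.
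\end{theorem}

In this range the randomized oracle complexity is thus $\Theta(k\eps^{-1}\log m)$. For constant $k$ so is the deterministic complexity. We do not know whether the factor $\log k$ can be removed deterministically.

\subsection{Multicommodity flow problem}
An instance consists of a capacitated graph and $k$ commodities, where commodity $i$ has terminals $s_i,t_i$ and a weight $\gamma_i>0$. The flows $f_1,\ldots,f_k$ must jointly respect the capacities. The \emph{maximum} problem (M-MCF) maximizes $\sum_i\gamma_i\,\mathtt{value}(f_i)$. The \emph{concurrent} problem (C-MCF) maximizes $F$ subject to $\mathtt{value}(f_i)=F\gamma_i$ for all $i$.

\begin{theorem}\label{thm:flow}
Consider an instance of M-MCF or C-MCF on a directed or undirected graph with $m$ edges and $O(m)$ nodes, with polynomially bounded integer capacities and weights. For $\eps\in(0,1/2]$, a feasible flow of value at least $(1-\eps)\mathrm{OPT}$ can be found deterministically with $O(k\eps^{-1}\log m\log k)$ exact single-commodity min-cost-flow calls and $\widetilde O(km\eps^{-1})$ further time. Each call has $O(m\log\frac1\eps)$ arcs and integer data of $O(\log\frac{mk}\eps)$ bits.
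\end{theorem}

Throughout, $\widetilde O$ hides factors polylogarithmic in the input size and in $1/\eps$. The reduction of~\cite{Kol} makes $O(k\eps^{-2}\log m\log\frac{km}\eps)$ calls, which may be approximate. Chen, Graur and Sidford~\cite{CGS} make $k\eps^{-1}m^{o(1)}$ calls to a convex-cost flow solver, and they ask whether $\widetilde O(k\eps^{-1})$ single-commodity computations suffice. Theorem~\ref{thm:flow} shows that they do, even with linear costs.

Wice~\cite[Theorem~2.1]{Wice} recently gave an exact min-cost-flow algorithm with expected time $(n+m)\log^{O(1)}(n+U)$ for $n$ nodes, $m$ arcs and integer data bounded by $U$. With this solver Theorem~\ref{thm:flow} gives expected time $\widetilde O(km\eps^{-1})$. Table~\ref{tab:flow} compares the bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\hline
work & problem & single-commodity calls & time\\
\hline
Radzik~\cite{Radzik} & C & $\widetilde O(k\eps^{-2})$ & $\widetilde O(km\eps^{-2})$\\
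Sherman~\cite{Sherman} & C, undirected & not used & $\widetilde O(km\eps^{-1})$\\
Chen-Graur-Sidford~\cite{CGS} & C, M & $k\eps^{-1}m^{o(1)}$, convex costs & $km^{1+o(1)}\eps^{-1}$\\
Kolmogorov~\cite{Kol} & M & $O(k\eps^{-2}\log m\log\frac{km}\eps)$ & $\widetilde O(km\eps^{-2})$\\
\textbf{this work} & C, M & $O(k\eps^{-1}\log m\log k)$ & $\widetilde O(km\eps^{-1})$\\
\hline
\end{tabular}
\caption{Algorithms for concurrent (C) and maximum (M) multicommodity flow. Calls with linear costs are charged the expected running time of~\cite{Wice}.}
\label{tab:flow}
\end{table}

\subsection{Explicit packing and covering LPs}
When each block is a single variable, the oracle is a one-dimensional search, and a sweep of Share-D can be parallelized.

\begin{theorem}\label{thm:lp}
Let $P,C$ be nonnegative matrices with $N$ nonzeros in total, and let $\eps\in(0,1/2]$. A deterministic algorithm finds $x\ge0$ with $Px\le(1+\eps)\one$ and $Cx\ge(1-\eps)\one$, or correctly reports that no $x\ge0$ satisfies $Px\le\one$ and $Cx\ge\one$. It uses $\widetilde O(N\eps^{-1})$ arithmetic operations and has depth $\widetilde O(\eps^{-1})$.
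\end{theorem}

Earlier width-independent algorithms for this problem take $\widetilde O(N\eps^{-2})$ time~\cite{Young14} or randomized $\widetilde O(N\eps^{-1}+m\eps^{-2}+k\eps^{-3})$ time~\cite{CQ}, for $m$ rows and $k$ variables. The $\eps^{-1}$ rate of~\cite{BSW} carries a factor of the width. For \emph{pure} packing or covering LPs, $\widetilde O(N\eps^{-1})$ time was achieved in~\cite{AO,WRM}, and depth $\widetilde O(\eps^{-1})$ was achieved very recently by Diakonikolas and Kornowski~\cite{DK}. They note that for mixed LPs no depth bound better than $\eps^{-2}$ was known.

\subsection{Other related work}

\myparagraph{Block oracles}
For packing rows, random and cyclic block methods with linear oracles go back to~\cite{GK,Radzik,VG}. Bienstock and Iyengar~\cite{BI} used separable quadratic subproblems to get an $\eps^{-1}$ rate, at the price of a polynomial factor in the dimension. The closest work is~\cite{CGS}, which treats packing rows together with a separable convex objective. It runs an extragradient method whose steps are $\ell_{q,p}$-regression problems, and this is where the factor $m^{o(1)}$ arises. Our algorithms have no such inner problem.

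\myparagraph{Origins of the techniques}
A proximal term scaled by the current row weights is the idea behind Sherman's area-convex regularizer~\cite{Sherman}, also used in~\cite{BSW,CGS}. Share-R combines it with random block updates, in the spirit of the primal-dual coordinate methods of~\cite{LM,ST}. Its initialization is the greedy load-balancing rule of Aspnes et al.~\cite{AAFPW}, and Share-D uses a similar rule to discourage overload. Raising variables geometrically in parallel is a device of~\cite{LN,Young01}.

The lower bound hides later pieces of an instance behind earlier ones, following Nemirovski~\cite{Nem}. It alternates the pieces between two blocks, as in the Euclidean bounds of Woodworth and Srebro~\cite{WS} for proximal oracles. We build the pieces from a bounded martingale, which yields the factor $\log m$.

\section{Algorithms and guarantees}
Ordinary MWU needs a step size $\eta=O(\eps)$ to control its second-order error. In our algorithms the curvature of the costs pays for this error, so $\eta$ does not depend on $\eps$. We write $a_+=\max\{a,0\}$.

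\myparagraph{Random order}
Let $\alpha=1/48$, and define $\mu,\Gamma:\mathbb R\to\mathbb R$ by
\[
 \mu(s)=\exp\bigl(\alpha(s-1)_+\bigr),\qquad \Gamma(0)=\Gamma'(0)=0,\qquad \Gamma''=\mu/4 .
\]
Algorithm~\ref{alg:R} stores one weight for each row and the latest answer of each block.

\begin{algorithm}[H]
\DontPrintSemicolon
\lFor{$i=1,\ldots,k$}{$(x_i,v_i)\leftarrow\Oracle(i,c)$ with $c_e(r)=r\exp\bigl(\alpha\sum_{j<i}v_{je}\bigr)$}
$w\leftarrow\one\in\mathbb R^m$\;
\For{$t=1,\ldots,T$}{
 $x^{(t)}\leftarrow(x_1,\ldots,x_k)$\;
 for all $e$: \ $s_e\leftarrow\sum_jv_{je}-1$, \ $q_e\leftarrow\frac12\sum_jv_{je}^2$, \ $w_e\leftarrow w_e/(1-\eta b_es_e/k)$\;
 draw $i\in[k]$ uniformly and independently\;
 let $c_e(r)=w_e\Bigl[\bigl(\Gamma'(s_e)+\eta b_e(1-q_e+s_ev_{ie})\bigr)r+\frac12\mu(s_e)(r-v_{ie})^2\Bigr]$\;
 $(x_i,v_i)\leftarrow\Oracle(i,c)$\;
}
return $\frac1T\sum_tx^{(t)}$
\caption{Share-R.}\label{alg:R}
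\end{algorithm}

\begin{theorem}\label{thm:R}
Let $\eta=1/500$ and $T\ge500k\eps^{-1}\ln(7200m/\delta)$. If~\eqref{eq:problem} is feasible, the output of Share-R is $\eps$-approximate with probability at least $1-\delta$.
\end{theorem}

\myparagraph{Cyclic order}
Fix an even convex function $\psi$ with $\psi(0)=0$ and slope $1$ on $(1,\infty)$, such that
\begin{equation}\label{eq:psi}
 |g|\le|d|\quad\mbox{and}\quad d^2\le2gd+\eps\qquad\forall d\in[-1,1],\ g\in\partial\psi(d).
\end{equation}
We use two choices. The \emph{smooth} one is $\psi(d)=d^2/2$ on $[-1,1]$. The \emph{piecewise-linear} one has slope $0$ on $(0,2^{-J})$ and slope $2^{-j}$ on $(2^{-j},2^{1-j})$ for $j=1,\ldots,J$, where $J=\lceil\frac12\log_2\frac1\eps\rceil$.

Each row $e$ keeps an \emph{account} $S_{ie}>0$ for each block $i$. The accounts determine \emph{quotas} $z_{ie}$, which sum to $1$ over the blocks, and a base price $w_e$. The cost offered to block $i$ is
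\begin{equation}\label{eq:cost}
 c_{ie}(r;u)=w_eb_er+w_ez_{ie}\,\psi\Bigl(\frac r{z_{ie}}-1\Bigr)+(u-2w_e)z_{ie}\,\psi\Bigl(\Bigl(\frac r{z_{ie}}-1\Bigr)_+\Bigr),
\end{equation}
where $u\ge2w_e$. On a packing row this cost is nondecreasing, and has slope $u$ beyond twice the quota. On a covering row we always take $u=2w_e$. The cost is then nonincreasing, and is constant beyond twice the quota.

\begin{algorithm}[H]
\DontPrintSemicolon
$S_{ie}\leftarrow T$ for all $i,e$\;
\For{$t=1,\ldots,T$}{
 for all $i,e$: \ $z_{ie}\leftarrow S_{ie}^{-p-1}/\sum_jS_{je}^{-p-1}$\;
 for all $e$: \ $w_e\leftarrow\eta\sum_jz_{je}S_{je}$, \ $u_e\leftarrow2w_e$\;
 \For{$i=1,\ldots,k$}{
  $(x_i^{(t)},v_i,\pi_i)\leftarrow\Oracle(i,c)$ with $c_e=c_{ie}(\,\cdot\,;u_e)$\;
  for all packing rows $e$: \ $u_e\leftarrow u_e\bigl(1+\frac43\eta(v_{ie}-2z_{ie})_+\bigr)$\;
 }
 for all $i,e$: \ $S_{ie}\leftarrow S_{ie}+1+\sum_j\pi_{je}v_{je}-\pi_{ie}$\;
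}
return $\frac1T\sum_tx^{(t)}$
\caption{Share-D.}\label{alg:D}
\end{algorithm}

\begin{theorem}\label{thm:D}
Let $p=\lceil5\ln k\rceil$, $\eta=\frac1{20p}$ and $T=\lceil\frac{2\ln(5m)}{\eta\eps}\rceil$. If~\eqref{eq:problem} is feasible, the output of Share-D is $\eps$-approximate. This remains true if the right-hand side of~\eqref{eq:oracle} is relaxed to $1/k$.
\end{theorem}

\myparagraph{Bit complexity}
Let $Q=24kmT$. The \emph{rounded} version of Share-D differs in three ways.
\begin{enumerate}
\item It replaces the exact values of $z_{ie}$ and $w_e$ by multiples of $1/Q$ in $[z_{ie},z_{ie}+2/Q]$ and $[w_e,w_e+2/Q]$, respectively.
\item After each update it rounds $u_e$ up to a multiple of $1/Q$, and $S_{ie}$ up to an integer.
\item It stops and declares infeasibility as soon as some row has $\min_iS_{ie}>4mT$ or $u_e>5mT$.
\end{enumerate}

\begin{theorem}\label{thm:bits}
Theorem~\ref{thm:D} also holds for the rounded version. On every instance its accounts are positive integers bounded by $(mk/\eps)^{O(1)}$. With the piecewise-linear $\psi$, all slopes and breakpoints of its costs are multiples of $2^{-J}/Q$ of absolute value at most $5mT$.
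\end{theorem}

To deduce Theorem~\ref{thm:main}, test whether the output is $\eps$-approximate, and declare infeasibility if it is not.

\section{Proofs of Theorems~\ref{thm:R},~\ref{thm:D}, and~\ref{thm:bits}}
Let $x^*$ be feasible. The nonnegative numbers $b_e(A_ix_i^*)_e$, $i\in[k]$, sum to at most $1$ on a packing row and to at least $1$ on a covering row. Raise them in the first case and scale them down in the second, until they sum to $1$. This gives vectors $\lambda_i\ge0$ with $(x_i^*,\lambda_i)\in\calK_i$. Hence
\begin{equation}\label{eq:lambda}
 \sum_i\lambda_i=\one,\qquad\quad \langle\pi,v-\lambda_i\rangle\le0\quad\mbox{for every answer $(x,v,\pi)$ of block $i$}.
\end{equation}
For the relaxed oracle the last bound is $1/k$. In each analysis,~\eqref{eq:lambda} bounds a potential that is affine in $\lambda$. We then show that a violated row would make this potential large.

\subsection{Analysis of Share-R}
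We have $\Gamma'(s)=s/4$ for $s\le1$ and $\Gamma'(s)=\frac14+12(\mu(s)-1)$ for $s\ge1$. It follows that, for $s\ge-1$,
\begin{equation}\label{eq:facts}
 |s|+1\le48\mu,\qquad s\Gamma'\ge\max\Bigl\{\frac{s^2}4,\,12s(\mu-1)\Bigr\},\qquad \frac{s^2}8\le\Gamma\le48|\Gamma'|\le576\mu .
\end{equation}
Here and below $\mu,\Gamma,\Gamma'$ are evaluated at $s$. The bound $\Gamma\le48|\Gamma'|$ is clear for $|s|\le1$, and it extends to $s\ge1$ because $\Gamma'\le12\mu=48\Gamma''$.

Fix a row and omit its index, so that $v,\lambda\in[0,1]^k$ and $\sum_i\lambda_i=1$. With $\sigma=\eta b$, $s=\sum_iv_i-1$ and $q=\frac12\|v\|_2^2$, define
\[
 H(v)=1+q-\langle v,\lambda\rangle+\Gamma(s)+\sigma s(1-q).
\]
We have $2q\le s+1\le48\mu$ and $q-\langle v,\lambda\rangle\ge-\frac12\|\lambda\|_2^2\ge-\frac12$. Also
$|\sigma s(1-q)|\le\eta|s|(1+|s|)\le\eta(1+2s^2)\le\eta+\Gamma$. Therefore
\begin{equation}\label{eq:H}
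 \tfrac13\le H(v)\le1200\mu .
\end{equation}

\begin{lemma}\label{lem:R}
For each $i$, let $v^{[i]}$ be obtained from $v$ by changing $v_i$ to some value $v_i+\Delta_i\in[0,1]$. Let $\beta_i=\Gamma'+\sigma(1-q+sv_i)$. Then
\[
 \sum_{i=1}^k\Bigl[H(v^{[i]})-\Bigl(1-\frac{\sigma s}k\Bigr)H(v)\Bigr]\le\sum_{i=1}^k(\beta_i+\mu\Delta_i)(v_i+\Delta_i-\lambda_i).
\]
\end{lemma}
\begin{proof}
Passing to $v^{[i]}$ adds $\Delta_i$ to $s$ and $v_i\Delta_i+\Delta_i^2/2$ to $q$. Expanding, we find that the $i$-th term on the left minus the $i$-th term on the right equals $F_i+G_i$, where
\begin{align*}
 F_i&=\frac{\sigma s}kH(v)-\beta_i(v_i-\lambda_i),\\
 G_i&=a_i\Delta_i+\Bigl(\frac12-\mu-\sigma\Bigl(\frac s2+v_i+\frac{\Delta_i}2\Bigr)\Bigr)\Delta_i^2+\bigl[\Gamma(s+\Delta_i)-\Gamma-\Gamma'\Delta_i\bigr],\\
 a_i&=(1-\mu)(v_i-\lambda_i)-2\sigma sv_i .
\end{align*}
Since $\sum_i(v_i-\lambda_i)=s$ and $\sum_iv_i(v_i-\lambda_i)=2q-\langle v,\lambda\rangle$, the unknown $\lambda$ cancels from the sum of the $F_i$:
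\[
 \sum_iF_i=-s\Gamma'+\sigma s\Gamma+\sigma^2s^2(1-q)\le-(1-48\eta)s\Gamma'+\eta^2s^2 .
\]

Next consider $G_i$. The function $\ln\mu$ is $\alpha$-Lipschitz and $|\Delta_i|\le1$, so the Taylor remainder in square brackets is at most $\frac18e^\alpha\mu\Delta_i^2\le\frac17\mu\Delta_i^2$. As $v_i+\Delta_i/2\in[0,1]$, we also have $|\sigma(s/2+v_i+\Delta_i/2)|\le48\eta\mu\le\mu/10$. Using $\mu\ge1$, we get
\[
 G_i\le a_i\Delta_i-\frac\mu4\Delta_i^2\le\frac{a_i^2}\mu .
\]
Now $\|v-\lambda\|_2^2\le\|v\|_2^2+\|\lambda\|_2^2\le s+2$, and $s+2\le3s$ whenever $\mu>1$. Hence
\[
 \sum_iG_i\le\frac{2(\mu-1)^2\|v-\lambda\|_2^2+8\eta^2s^2\|v\|_2^2}\mu\le6s(\mu-1)+384\eta^2s^2 .
\]
By~\eqref{eq:facts}, $\sum_i(F_i+G_i)\le\bigl(-1+48\eta+\frac12+1540\eta^2\bigr)s\Gamma'\le0$.
\end{proof}

\myparagraph{Bounding the potential}
Let $\Phi=\sum_ew_eH_e$, where $H_e$ is the value of $H$ on row $e$. Condition on the state at the start of an iteration, and let $w'_e=w_e/(1-\eta b_es_e/k)$ be the new weights. They are positive because $|s_e|\le k$, and they do not depend on the block that is drawn.

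Let $v_{ie}+\Delta_{ie}$ be the shares that the oracle would return if block $i$ were drawn. Their slopes are $w'_e(\beta_{ie}+\mu(s_e)\Delta_{ie})$. Multiply Lemma~\ref{lem:R} by $w'_e/k$ and sum over the rows. The left-hand side becomes the expected change of $\Phi$, and the right-hand side is nonpositive by~\eqref{eq:lambda}. So $\mathbb E\,\Phi$ never increases.

To bound the initial value, let $y^{(i)}_e=\exp(\alpha\sum_{j<i}v_{je})$ for the shares computed in the first line of the algorithm. By~\eqref{eq:lambda},
\[
 \|y^{(i+1)}\|_1-\|y^{(i)}\|_1\le2\alpha\langle y^{(i)},v_i\rangle\le2\alpha\langle y^{(i)},\lambda_i\rangle\le2\alpha\langle y^{(k+1)},\lambda_i\rangle .
\]
Summing over $i$ gives $\|y^{(k+1)}\|_1\le m/(1-2\alpha)\le2m$. Since $\mu(s_e)\le y_e^{(k+1)}$, inequality~\eqref{eq:H} shows that initially $\Phi\le2400m$.

\myparagraph{Proof of Theorem~\ref{thm:R}}
By~\eqref{eq:H} and Markov's inequality, with probability at least $1-\delta$ all final weights are at most $7200m/\delta$. Let $s_e^{(t)}$ be the value of $s_e$ in iteration $t$. The definition of $\calK_i$ gives $(\sum_iA_ix_i^{(t)}-b)_e\le b_es_e^{(t)}$. Since $-\ln(1-a)\ge a$, the final weights satisfy $\ln w_e\ge\frac\eta k\sum_tb_es_e^{(t)}$. So the output violates row $e$ by at most $\frac k{\eta T}\ln\frac{7200m}\delta\le\eps$. \qed

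\subsection{Analysis of Share-D}\label{sec:D}

\myparagraph{Bounding the potential}
Let $\Phi=\sum_{i,e}\lambda_{ie}S_{ie}$. Initially $\Phi=mT$. By~\eqref{eq:lambda}, a sweep changes $\Phi$ by
$m+\sum_i\langle\pi_i,v_i-\lambda_i\rangle\le m+1$. Rounding the accounts up would add at most $m$ more. With or without rounding, we therefore always have
\begin{equation}\label{eq:Phi}
 \sum_e\min_iS_{ie}\le\Phi\le4mT .
\end{equation}

\myparagraph{Growth of the accounts}
Fix a row and omit its index. For $S\in\mathbb R_{>0}^k$ let $z$ be the quotas, and put
\[
 M(S)=\Bigl(\frac1k\sum_iS_i^{-p}\Bigr)^{-1/p},\qquad W=\sum_iz_iS_i=\frac{\sum_iS_i^{-p}}{\sum_iS_i^{-p-1}},\qquad w=\eta W .
\]
The power mean $M$ is monotone, concave and homogeneous, so $M(S+a\one)\ge M(S)+a$ for $a\ge0$. Jensen's inequality gives $\frac1k\sum_iS_i^{-p-1}\ge M(S)^{-p-1}$, and $k^{1/p}\le e^{1/5}\le\frac54$. Thus
\begin{equation}\label{eq:means}
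 \min_iS_i\le W\le M(S)\le\tfrac54\min_iS_i .
\end{equation}
Note also that $p\ge4$ and $\eta\le1/80$.

\begin{lemma}\label{lem:D}
Let $d_i\in[-1,1]$, $g_i\in\partial\psi(d_i)$ and $X\ge0$. Define
\[
 D_i=\sum_jz_j(b+g_j)(1+d_j)-(b+g_i),\qquad \widehat S=S+wD .
\]
Then $\widehat S$ is positive, and every $S'\ge\widehat S+\frac43W(e^{\eta X}-1)\one$ satisfies
\[
 \ln M(S')\ge\ln M(S)+\eta\Bigl(b\sum_iz_id_i+X-\frac\eps3\Bigr).
\]
\end{lemma}
\begin{proof}
Write $\bar g=\sum_jz_jg_j$ and $\bar D=\sum_jz_j(b+g_j)d_j$. Then $D_i=\bar D+\bar g-g_i$, so $|D_i|\le4$ and $\sum_iz_iD_i=\bar D$. By Cauchy--Schwarz and~\eqref{eq:psi},
\begin{equation}\label{eq:second}
 \sum_iz_iD_i^2=\bar D^2+\sum_iz_i(g_i-\bar g)^2\le5\sum_iz_id_i^2\le10\sum_iz_ig_id_i+5\eps .
\end{equation}
Let $a_i=wD_i/S_i$. By~\eqref{eq:means}, $|a_i|\le5\eta=\frac1{4p}$, so $\widehat S$ is positive. Bernoulli's inequality gives $(1-\frac1{4p})^{p+2}\ge\frac58$, and then Taylor's theorem gives
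\[
 (1+a_i)^{-p}\le1-pa_i+\tfrac45p(p+1)a_i^2\le1-pa_i+p^2a_i^2 .
\]
Since $S_i^{-p}/\sum_jS_j^{-p}=z_iS_i/W$, we obtain
\[
 \ln\frac{M(\widehat S)}{M(S)}=-\frac1p\ln\sum_i\frac{z_iS_i}W(1+a_i)^{-p}
 \ge\sum_i\frac{z_iS_i}W(a_i-pa_i^2)
 \ge\eta\Bigl(\bar D-\frac1{16}\sum_iz_iD_i^2\Bigr).
\]
The last step uses $p\eta W/S_i\le1/16$. We have $\bar D=b\sum_iz_id_i+\sum_iz_ig_id_i$, and $g_id_i\ge0$ because $\psi$ is even and convex. By~\eqref{eq:second}, the right-hand side is therefore at least $\eta(b\sum_iz_id_i-\eps/3)$.

Finally, $M(\widehat S)\le(1+5\eta)M(S)\le\frac{17}{16}\cdot\frac54W\le\frac43W$. Hence
\[
 M(S')\ge M(\widehat S)+\tfrac43W(e^{\eta X}-1)\ge M(\widehat S)\,e^{\eta X}.\qedhere
\]
\end{proof}

\myparagraph{Proof of Theorem~\ref{thm:D}}
Consider one row during one sweep that starts with positive accounts $S$. Split each share as
\[
 v_i=z_i(1+d_i)+\xi_i,\qquad d_i=\min\{v_i/z_i-1,\,1\},\qquad \xi_i=(v_i-2z_i)_+ .
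\]
Let $X=\sum_i\xi_i$ for a packing row and $X=0$ for a covering row. In both cases
\begin{equation}\label{eq:load}
 b\sum_iz_id_i+X\ge b\Bigl(\sum_iv_i-1\Bigr).
\end{equation}
By~\eqref{eq:cost}, the slopes have the form $\pi_i=w(b+g_i)+h_i$, where $g_i\in\partial\psi(d_i)$ and $h_i$ comes from the last term. Let $\bar u$ be the value of $u$ at the end of the sweep. We claim that
\begin{equation}\label{eq:sweep}
 0\le h_i\le\bar u-2w,\qquad \sum_i\pi_i\xi_i\ge\frac3{4\eta}(\bar u-2w),\qquad \bar u\ge2we^{\eta X}.
\end{equation}
For a covering row this holds because $\bar u=2w$, $h_i=0$ and $\pi_i\xi_i=0$. For a packing row, the first inequality holds because $u$ only grows. If $\xi_i>0$, then $\pi_i$ is the current value of $u$. So block $i$ raises $u$ by exactly $\frac43\eta\pi_i\xi_i$, which gives the second inequality. The third follows from $\xi_i\le1$ and
\begin{equation}\label{eq:exp}
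 1+\tfrac43a\ge e^a\qquad\forall a\in[0,\tfrac12].
\end{equation}

By~\eqref{eq:sweep}, the new accounts $S'$ satisfy
\begin{equation}\label{eq:new}
 S_i'-1\ \ge\ \widehat S_i+\sum_j\pi_j\xi_j-h_i\ \ge\ \widehat S_i+\Bigl(\frac3{4\eta}-1\Bigr)(\bar u-2w)\ \ge\ \widehat S_i+\frac43W(e^{\eta X}-1).
\end{equation}
The last step uses $(\frac3{4\eta}-1)\cdot2\eta\ge\frac43$. In particular, the accounts stay at least $1$. Lemma~\ref{lem:D} and~\eqref{eq:load} show that sweep $t$ increases $\ln M$ on row $e$ by at least
\[
 \eta\Bigl(\Bigl(\sum_iA_ix_i^{(t)}-b\Bigr)_e-\frac\eps3\Bigr).
\]
Initially $M=T$. At the end $M\le5mT$, by~\eqref{eq:Phi} and~\eqref{eq:means}. So the output violates row $e$ by at most $\frac{\ln(5m)}{\eta T}+\frac\eps3\le\frac56\eps$. \qed

\subsection{Finite precision: proof of Theorem~\ref{thm:bits}}
Consider a row at the start of a sweep, when the algorithm has not yet stopped. Let $z,w$ be the exact values for the current accounts, and let $\tilde z,\tilde w$ be the rounded ones. By~\eqref{eq:means} and the stopping rule, $w\le mT/16$, so $\tilde w\le mT/2$. Imagine completing the sweep without the stopping rule. Define $d_i,\xi_i,g_i,h_i,X$ as above from $\tilde z,\tilde w$, but define $D$ and $\widehat S$ from $z,w$.

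Three errors enter the first two inequalities of~\eqref{eq:new}.
\begin{itemize}
\item Using $\tilde z$ changes $D_i$ by at most $8k/Q$, and hence an account by at most $4kmT/Q$.
\item Using $\tilde w$ changes $wD_i$ by at most $8/Q$.
\item The roundings of $u$ contribute at most $k/Q$ to $\bar u-2\tilde w$, beyond the increments $\frac43\eta\pi_i\xi_i$. So the second inequality of~\eqref{eq:sweep} loses at most $k/(\eta Q)\le kT/Q$.
\end{itemize}
These errors sum to at most $1$, and the term $+1$ in the update absorbs them. We still have $\bar u\ge2\tilde we^{\eta X}$, and $\tilde w\ge w$. Hence
\begin{equation}\label{eq:rounded}
 S_i'\ge\widehat S_i+\Bigl(\frac3{4\eta}-1\Bigr)(\bar u-2\tilde w)\ge\widehat S_i+\frac43W(e^{\eta X}-1).
\end{equation}
So the new accounts are positive integers, and Lemma~\ref{lem:D} applies. Inequality~\eqref{eq:load} now holds up to an error of $4k/Q\le\eps/6$. The bound on the final violation becomes $\frac56\eps+\frac16\eps=\eps$.

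On a feasible instance,~\eqref{eq:Phi} gives $\min_iS_i'\le4mT$. Then~\eqref{eq:rounded} gives $\bar u\le2\tilde w+4mT\le5mT$. So the stopping rule is never triggered.

On any instance, the stopping rule keeps all slopes in $[-5mT,5mT]$. An account therefore grows by at most $5mT(k+1)+2$ in a sweep. The claim about slopes and breakpoints follows from~\eqref{eq:cost}. To compute $\tilde z$ and $\tilde w$, evaluate the numbers $(\min_jS_j/S_i)^{p+1}$ in fixed-point arithmetic. They lie in $[0,1]$, their sum lies in $[1,k]$, and the accounts are polynomially bounded, so $O(\log\frac{mk}\eps)$ bits suffice. \qed

\section{Lower bound}
We now prove Theorem~\ref{thm:lower}. As usual, an algorithm must work whichever valid answers the oracle gives. Set
\[
 K=\lfloor k/2\rfloor,\qquad n=\lfloor m/k\rfloor,\qquad \theta=24\eps,\qquad L=\Bigl\lfloor\frac{\ln n}{400\eps}\Bigr\rfloor,\qquad R=5kL .
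\]
If $C$ is large enough, then $n\ge\sqrt m$, $L\ge2$ and $n^{1/4}\ge40kL^2/\eps$. We show that $KL/200=\Omega(k\eps^{-1}\log m)$ calls do not suffice.

\myparagraph{The instances}
Group the blocks into $K$ pairs, and give each pair its own $n$ packing rows. Leftover rows and blocks are zero. The two blocks of a pair are subsets of $[0,1]^n$, and their rows require $x_1+x_2\le\one$. The pairs are generated independently, as follows.

Let $\mathbb P$ be the law of the following Markov chain of $L$ steps on $\{0,\frac13,\frac23,1\}$. It starts at $\frac13$ with probability $\frac1{2-\theta}$, and at $\frac23$ otherwise. From $\frac13$ or $\frac23$ it moves up by $\frac13$ with probability $\theta$, moves down by $\frac13$ with probability $\theta$, and otherwise stays. The states $0$ and $1$ are absorbing. This chain is a martingale.

Let the coordinates of $Z_0,\ldots,Z_L\in[0,1]^n$ be $n$ independent copies of the chain, and put $Z_{L+1}=Z_L$. For $1\le j\le L+1$ define
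\[
 Y_j=\begin{cases}Z_j&j\mbox{ odd}\\ \one-Z_j&j\mbox{ even}\end{cases}
 \qquad\quad
 B_j=\bigl\{x\in[0,1]^n:\ \|x-Y_j\|_2\le R(L+1-j)\bigr\}.
\]
In a \emph{complete} pair, the first block is the convex hull of the sets $B_j$ with $j$ odd, and the second is the convex hull of those with $j$ even. A complete pair is feasible, because $Y_L+Y_{L+1}=\one$. A \emph{broken} pair is defined in the same way, with $B_{L+1}$ omitted.

\begin{lemma}\label{lem:broken}
With probability at least $0.99$, a broken pair has no $\eps$-approximate solution.
\end{lemma}
\begin{proof}
Let $\mathbb Q$ be the law of a second chain with the same initial distribution. At odd steps it moves from $\frac13$ to $\frac23$ with probability $\theta$. At even steps it moves from $\frac23$ to $\frac13$ with probability $\theta$. It makes no other moves. Under $\mathbb Q$, induction shows that each coordinate of $Y_j$, $1\le j\le L$, equals $\frac23$ with probability $\frac{1-\theta}{2-\theta}+\frac\theta{2-\theta}=\frac1{2-\theta}$, and equals $\frac13$ otherwise. Its mean is thus at least $\frac12+\frac\theta{12}=\frac12+2\eps$.

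On every path, $d\mathbb Q/d\mathbb P\le(1-2\theta)^{-L}\le e^{4\theta L}\le n^{1/4}$. Let $y_e$ be $1/n$ times this likelihood ratio for the path of coordinate $e$. Then $\|y\|_2\le n^{-1/4}$, and under $\mathbb P$
\[
 \mathbb E\langle y,\one\rangle=1,\qquad \mathbb E\langle y,Y_j\rangle\ge\tfrac12+2\eps\quad(1\le j\le L).
\]
Each of these $L+1$ inner products is a sum of $n$ independent terms in $[0,n^{-3/4}]$, so its variance is at most $n^{-1/2}$. By Chebyshev's inequality, all of them are within $\eps/4$ of their means, except with probability $16(L+1)/(\eps^2\sqrt n)\le0.01$.

In that case every $x\in B_j$ with $j\le L$ satisfies
$\langle y,x\rangle\ge\frac12+\frac74\eps-RLn^{-1/4}\ge\frac12+\frac32\eps$.
So any points $x_1,x_2$ of the two blocks have $\langle y,x_1+x_2\rangle\ge1+3\eps>(1+\eps)\langle y,\one\rangle$. Since $y\ge0$, some row is violated by more than $\eps$.
\end{proof}

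\myparagraph{A simulated oracle}
Consider an algorithm that makes at most $KL/200$ calls. We answer its $t$-th call to a given pair as follows. Let $j=2t-1$ if the call is to the first block, and $j=2t$ if it is to the second. By a fixed rule, return an answer that would be valid if the block were
\[
 \operatorname{conv}\bigcup\bigl\{B_l:\ l\le\min\{j,L+1\},\ l\equiv j\ (\mathrm{mod}\ 2)\bigr\}.
\]
This answer depends on the chains of the pair only up to time $j$. The values of $j$ increase from call to call, so we may sample the chains as they are needed.

\begin{lemma}\label{lem:sim}
With probability at least $0.99$, all simulated answers are valid for the instance in which every pair is complete.
\end{lemma}
\begin{proof}
Condition on everything sampled up to a given answer $(x,v,\pi)$ of block $i$, and let $j$ be as above. For $x'\in[0,1]^n$, the minimum of $\langle\pi,v'\rangle$ over $A_ix'\le v'\le\one$ is an affine function of $x'$. Let $U\subseteq[0,1]^n$ be the convex set on which this function is smaller than $\langle\pi,v\rangle$. By~\eqref{eq:oracle}, $U$ misses every $B_l$ with $l\le j$ and $l\equiv j$. Since the function is affine, the answer is invalid only if $U$ meets some $B_l$ with $l\ge j+2$ and $l\equiv j$.

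Fix such an $l\le L+1$, and assume that $U$ is nonempty. The Euclidean distance $f$ to $U$ is convex and $1$-Lipschitz. As $U$ misses $B_j$, we have $f(Y_j)\ge R(L+1-j)$. The conditional mean of $Y_l$ is $Y_j$, so $\mathbb Ef(Y_l)\ge f(Y_j)$ by Jensen's inequality.

The coordinates of $Y_l$ are conditionally independent and lie in $[0,1]$. Resampling coordinate $e$ lowers $f(Y_l)$ by at most $|g_e|$, where $g$ is a subgradient of $f$ at $Y_l$. The Efron--Stein inequality therefore gives $\operatorname{Var}f(Y_l)\le\mathbb E\|g\|_2^2\le1$; this is the convex Poincar\'e inequality~\cite[Chapter~3]{BLM}.

If $U$ meets $B_l$, then $f(Y_l)\le R(L+1-l)\le\mathbb Ef(Y_l)-2R$. By Chebyshev's inequality this has probability at most $1/(4R^2)$. There are at most $kL$ calls and at most $L$ values of $l$, and $kL^2/(4R^2)\le0.01$.
\end{proof}

\myparagraph{Proof of Theorem~\ref{thm:lower}}
Let $a$ be the probability that the simulated run declares infeasibility. The instance with all pairs complete is feasible, so Lemma~\ref{lem:sim} gives $a\le\frac13+0.01$.

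Now break one pair, chosen uniformly and independently of the simulated run. At most $K/100$ pairs receive more than $L/2$ calls. So with probability at least $0.99$, all answers for the chosen pair have $j\le L$ and lie in its broken blocks. Such an answer, if valid for the complete block, is also valid for the smaller broken block. Hence with probability at least $0.98$ the simulated run is a valid run on the new instance. By Lemma~\ref{lem:broken}, with probability at least $0.99$ the only correct output on that instance is to declare infeasibility. Thus $a\ge\frac23-0.03$, a contradiction. \qed

\section{Maximum and concurrent multicommodity flow}
We derive Theorem~\ref{thm:flow} from the rounded version of Share-D with the piecewise-linear $\psi$. We may assume that all capacities $\capa_e$ are positive and that the graph is directed. Indeed, an undirected edge $\{a,a'\}$ can be replaced by the arcs $(a,o),(a',o),(o,o'),(o',a),(o',a')$ of the same capacity, where $o,o'$ are new nodes.

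\myparagraph{The blocks}
Consider M-MCF with a target value $F$. As in~\cite{Kol}, we use one packing row for each arc and one covering row, denoted $\circ$, for the objective. For commodity $i$ add a return arc $\circ=(t_i,s_i)$ with $\capa_\circ=F/\gamma_i$. Let $\calX_i$ be the set of feasible circulations $f$ in this graph, and let $(A_if)_e=b_ef_e/\capa_e$. Then~\eqref{eq:problem} is feasible exactly when $F\le\mathrm{OPT}$. Dividing an $\eps$-approximate solution by $1+\eps$ gives a feasible flow of value at least $(1-2\eps)F$.

\myparagraph{The oracle}
Replace arc $e$ by parallel arcs, one for each linear piece of $c_e$ on $[0,1]$. A piece of length $\ell$ and slope $\beta$ gets capacity $\ell\capa_e$ and unit cost $\beta/\capa_e$. Round all unit costs down to a common grid, fine enough that the corresponding slopes change by at most $\zeta=\frac1{k(m+1)}$. By Theorem~\ref{thm:bits}, the data can be scaled to integers of $O(\log\frac{mk}\eps)$ bits, provided that $F$ has this many bits.

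Compute a minimum-cost circulation $f$ and optimal node potentials $\phi$. If the solver does not return potentials, one more call finds them. Join a new root to all nodes of the residual graph by arcs of cost zero, remove the capacities, and send one unit to every node at minimum cost. The arcs that carry flow lie on shortest paths from the root, so a graph search recovers the distances $\phi$.

Let $v_e=f_e/\capa_e$ and $\tau_e=\capa_e\cdot(\phi_{\mathrm{head}(e)}-\phi_{\mathrm{tail}(e)})$. Let $\pi_e$ be the point of $\partial c_e(v_e)$ nearest to $\tau_e$. The rounded slopes are nondecreasing, so we may assume that the pieces of each arc are filled from left to right. Complementary slackness then gives
\[
 v_e>0\ \Rightarrow\ \pi_e\le\tau_e+\zeta,\qquad\quad v_e<1\ \Rightarrow\ \pi_e\ge\tau_e-\zeta .
\]
Take any $(f',v')\in\calK_i$ and put $v''_e=f'_e/\capa_e$. Since $b_e\pi_e\ge0$, we have $\langle\pi,v'\rangle\ge\langle\pi,v''\rangle$. Since $f-f'$ conserves flow at every node, $\langle\tau,v-v''\rangle=0$. Therefore
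\[
 \langle\pi,v-v'\rangle\le\langle\pi-\tau,v-v''\rangle\le(m+1)\zeta=1/k .
\]
This is the accuracy required by Theorem~\ref{thm:D}. So one target can be tested with $O(k\eps^{-1}\log m\log k)$ calls.

For C-MCF, drop the covering row and require flow $F\gamma_i$ on the return arc. The same argument applies.

\myparagraph{Searching for the value}
Computing a maximum flow for each commodity separately determines $\mathrm{OPT}$ within a factor of $k$, and detects the case $\mathrm{OPT}=0$. Test the $O(\log k)$ powers of two around this range at a small constant accuracy. By~\cite[Theorem~1]{Kol} with $\rho=1$, each such test takes $O(k\log m)$ min-cost-flow calls. We obtain bounds $F_-\le\mathrm{OPT}\le F_+\le4F_-$ and a feasible flow of value at least $F_-$.

While the gap $G=F_+-F_-$ exceeds $\eps F_+$, use Share-D to test the midpoint with accuracy $G/(8F_+)$. A returned solution yields a feasible flow of value at least $F_-+G/4$, and we raise $F_-$ by $G/4$. If the test declares infeasibility, we lower $F_+$ by $G/4$. The gap shrinks by a factor of $3/4$ each time. So the costs of the tests form a geometric series with sum $O(k\eps^{-1}\log m\log k)$, and all targets have $O(\log\frac{mk}\eps)$ bits. Outside the calls, a sweep takes $\widetilde O(km)$ time. This proves Theorem~\ref{thm:flow}.

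\section{Mixed packing and covering LPs}
It remains to prove Theorem~\ref{thm:lp}. Let $a_{ei}\ge0$ be the coefficient of variable $i\in[k]$ in row $e\in[m]$. A variable that occurs in no packing row can be made large and removed, together with the covering rows that contain it. An empty packing row can be removed, and an empty covering row proves infeasibility. Scale each remaining variable so that its largest packing coefficient is $1$, and let $\calX_i=[0,1]$.

We run Share-D with the smooth $\psi$ and with shares $v_{ie}=a_{ei}x_i$, which may exceed $1$ on covering rows. A row keeps accounts only for the variables that occur in it. Accordingly, we take $\lambda$ and the mean $M$ over these variables; the estimates of Section~\ref{sec:D} are unaffected. That section uses only two facts about the slopes of a sweep: the bound $\langle\pi_i,v_i-\lambda_i\rangle\le0$, and~\eqref{eq:sweep}. So it suffices to give a parallel sweep with these two properties on feasible instances.

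\myparagraph{A parallel sweep}
Let $f_i(x;u)=\sum_{e:a_{ei}>0}c_{ie}(a_{ei}x;u_e)$ and $\Lambda=\lceil\ln(10mT)\rceil$. Define levels
\[
 \ell_0=0,\qquad \ell_1=\frac1k,\qquad \ell_{j+1}=\min\Bigl\{1,\Bigl(1+\frac1{4\Lambda}\Bigr)\ell_j\Bigr\},
\]
ending with the first level that equals $1$. Start from $x=0$ and $u^{(1)}=2w$. Stage $j=1,2,\ldots$ has two steps.
\begin{enumerate}
\item A variable is \emph{active} if $x_i=\ell_{j-1}$. In parallel, every active variable moves to a minimizer of $f_i(\,\cdot\,;u^{(j)})$ on $[\ell_{j-1},\ell_j]$.
\item Every packing row computes the resulting increase $\Delta_e$ of $X_e=\sum_i(a_{ei}x_i-2z_{ie})_+$, and sets $u_e^{(j+1)}=u_e^{(j)}(1+\frac43\eta\Delta_e)$. Covering rows keep $u_e=2w_e$.
\end{enumerate}
There are $O(\Lambda\log k)$ stages. The derivative of $f_i$ is piecewise linear, with $O(1)$ breakpoints for each nonzero. Using sorting and prefix sums, a stage takes $\widetilde O(N)$ work and polylogarithmic depth. Since $T=\widetilde O(\eps^{-1})$, the total work and depth are as claimed.

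\myparagraph{The slopes}
Let $j$ be the last stage in which variable $i$ is active. If $j=1$ or $x_i>\ell_{j-1}$, the final value $x_i$ is a local, and hence global, minimizer of $f_i(\,\cdot\,;u^{(j)})$ on $[0,1]$. In this case put $\tilde u=u^{(j)}$. Otherwise $x_i=\ell_{j-1}>0$, and
\[
 f_i'(x_i;u^{(j-1)})\le0\le f_i'(x_i;u^{(j)}).
\]
As $f_i'$ is affine in $u$, we can compute a point $\tilde u$ on the segment between $u^{(j-1)}$ and $u^{(j)}$ with $f_i'(x_i;\tilde u)=0$. In both cases set $\pi_{ie}=c_{ie}'(v_{ie};\tilde u_e)$. Optimality of $x_i$ and the signs $b_e\pi_{ie}\ge0$ give
\[
 \langle\pi_i,v_i\rangle\le\sum_e\pi_{ie}a_{ei}x_i^*\le\langle\pi_i,\lambda_i\rangle .
\]

We have $2w\le\tilde u\le\bar u$, which gives the first inequality of~\eqref{eq:sweep}. Moreover, $\tilde u\ge u^{(j')}$ for every stage $j'$ in which $x_i$ increased. So on a packing row, $\sum_i\pi_{ie}\xi_{ie}$ is at least the sum of $u_e\Delta_e$ over the stages. That sum equals $\frac3{4\eta}(\bar u_e-2w_e)$, which gives the second inequality. On covering rows~\eqref{eq:sweep} holds as before. By the first two steps of~\eqref{eq:new}, the accounts stay at least $1$ on every instance, and so $w_e\ge\eta$.

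\myparagraph{Bounding the overload}
By~\eqref{eq:exp}, the third inequality of~\eqref{eq:sweep} follows if $\eta\Delta_e\le\frac12$ in every stage. We prove this by induction on the stage. Let $X_e$ and $u_e$ be the values at its start, so that $u_e\ge2w_ee^{\eta X_e}\ge2\eta e^{\eta X_e}$. In the first stage $\Delta_e\le\sum_ia_{ei}/k\le1$. For a later stage there are two cases.

Suppose that $\eta X_e\le\Lambda$. The load $\sum_ia_{ei}x_i$ is at most $2+X_e$, and it grows by a factor of at most $1+\frac1{4\Lambda}$. Hence $\eta\Delta_e\le\frac{2\eta+\Lambda}{4\Lambda}\le\frac12$.

Suppose that $\eta X_e>\Lambda$. Step 1 does not increase $\sum_if_i(x_i;u)$. It increases the cost on row $e$ by at least $u_e\Delta_e$, and it decreases the cost on no packing row. On a covering row $e'$ the cost can fall by at most $\sum_i2w_{e'}\cdot2z_{ie'}=4w_{e'}$. By~\eqref{eq:Phi} and~\eqref{eq:means},
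\[
 u_e\Delta_e\le4\sum_{e'}w_{e'}\le20\eta mT .
\]
Thus $\Delta_e\le10mTe^{-\Lambda}\le1$. This completes the induction.

On a feasible instance the output is therefore $\eps$-approximate, as in Theorem~\ref{thm:D}. If it is not, we report infeasibility. This proves Theorem~\ref{thm:lp}.

\end{document}
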